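\documentclass{amsart}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[all]{xy}
\title{Maps of spherical group rings and string topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\Sph{\mathbb{S}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\X{\mathfrak{X}}
\def\Y{\mathcal{Y}}
\def\Rep{{\rm Rep}}
\def\End{{\rm End}}
\def\Map{{\rm Map}}
\def\Tot{{\rm Tot}}
\def\Perf{{\rm Perf}}
\def\Pic{{\rm Pic}}
\def\Out{{\rm Out}}
\def\tr{{\rm tr}}
\def\id{{\rm id}}
\def\nc{{\rm nc}}
\def\co{{\rm co}}
\def\pc{^{\wedge}_p}

\begin{document}

\begin{abstract}
For compact Lie groups $G$ and $H$, with $H$ connected, we classify the maps of associative ring spectra between the $p$-complete group rings $\Sph[G]$ and $\Sph[H]$. The augmented ones correspond bijectively to compatible families of homomorphisms to $H$ from the finite $p$-subgroups of $G$. Thus the obstructions which arise in classifying maps $BG \to BH$ disappear on passing to group rings. The theorem extends to targets given by quotient stacks, and contains ring-theoretic forms of the Dwyer--Zabrodsky theorem and the Sullivan conjecture. As applications, we compute the derived Picard group of $\Sph[G]$ for connected $G$, and show that the string topology prospectrum $LBG^{-TBG}$ is a complete invariant of connected compact Lie groups.
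\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact Lie group. Gruher and Westerland \cite{gw} identified the string topology prospectrum $LBG^{-TBG}$ of \cite{gs} with the homotopy fixed point prospectrum $G^{hG}$, whose limit is the topological Hochschild cohomology of the group ring $\Sigma^\infty G_+$. Hochschild cohomology is a linear invariant: it describes a space of ring maps in the vicinity of one given map \cite{lazarev}. In this article we solve the corresponding non-linear problem, at each prime, by finding all of the maps. We then use the answer to determine how much of $G$ is retained by its string topology.

\subsection{Maps of group rings}

Fix a prime $p$. Write $\Sph$ for the $p$-complete sphere, and $\Sph[Z]$ for the $p$-completion of $\Sigma^\infty Z_+$. For a finite $p$-group $P$ and a compact Lie group $H$, let $\Rep(P,H)$ be the set of conjugacy classes of homomorphisms $P \to H$. Put
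$$\Rep_p(G,H) := \varprojlim_{P} \, \Rep(P,H),$$
where the limit is over the finite $p$-subgroups of $G$ and the homomorphisms between them given by conjugation in $G$. For example, $\Rep_p(G,U(n))$ is the set of class functions on the elements of $p$-power order in $G$ which restrict to a character of degree $n$ on every finite $p$-subgroup.

The problem of describing maps $BG \to BH$ by algebraic data goes back to Adams and Mahmud \cite{am}. The theorem of Dwyer and Zabrodsky \cite{dz} solves it when $G$ is a finite $p$-group, and so provides a function
$$[BG, BH\pc] \longrightarrow \Rep_p(G,H).$$
Its image and fibres are governed by obstructions in higher limits, studied by Jackowski, McClure and Oliver \cite{jmo}. These do not always vanish; in particular the function need not be injective \cite{jmorev}. Our main result says that there are no such obstructions for group rings.

\begin{theorem} \label{main_thm}
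Let $G$ and $H$ be compact Lie groups. Let $A = \Sph[\Omega(BH\pc)]$, so that $A = \Sph[H]$ when $\pi_0 H$ is a $p$-group. The following sets are in natural bijection:
\begin{enumerate}
\item $\Rep_p(G,H)$. \label{rep_item}
\item The augmented maps of ring spectra $\Sph[G] \to A$, up to homotopy and conjugation by units of $\pi_0 A$. \label{ring_item}
\item The homotopy classes of maps of spectra $\Sph[BG] \to \Sph[BH]$ which preserve the diagonal and the counit up to homotopy. \label{coring_item}
\end{enumerate}
If $H$ is connected, conjugation may be omitted from (\ref{ring_item}).
\end{theorem}

We prove this with $BH$ replaced by the Borel construction of any finite $H$-complex, provided that it is connected with finite fundamental group (Theorem \ref{general_thm}). When $H$ is trivial, this gives an analogue of Miller's theorem \cite{miller}.

\begin{corollary} \label{sullivan_cor}
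If $X$ is a simply connected finite complex, every augmented ring map $\Sph[G] \to \Sph[\Omega X]$ is homotopic to the composite $\Sph[G] \to \Sph \to \Sph[\Omega X]$.
\end{corollary}

It is essential to work over the sphere. Maps of dga's $C_*(S^1;\Z_p) \to C_*(SU(2);\Z_p)$ are classified by an arbitrary element of $H^4(BS^1;\Z_p) = \Z_p$, their second Chern class. By Theorem \ref{main_thm}, those which lift to augmented maps over $\Sph$ are exactly those with Chern class $-k^2$ for some $k \in \Z_p$.

Theorem \ref{main_thm} has several relatives. Weiss \cite{weiss} proved the statement analogous to $(\ref{rep_item}) \cong (\ref{ring_item})$ for the ordinary group rings $\Z_p[P]$ of finite $p$-groups. Carmeli, Nikolaus and Yuan \cite{cny} showed that $E_\infty$ maps between the spherical group rings of finitely generated abelian groups come from homomorphisms. Their argument depends on power operations, which associative ring spectra do not have. For finite $G$ and $H$, Ragnarsson \cite{ragnarsson} constructed the stable map associated to a fusion-preserving homomorphism of Sylow subgroups, which is the passage from (\ref{rep_item}) to (\ref{coring_item}). The main content of Theorem \ref{main_thm} is the comparison with (\ref{ring_item}). It does not decide which elements of $\Rep_p(G,H)$ come from maps of spaces.

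\subsection{Consequences for string topology}

A ring map $\varphi \colon \Sph[G] \to A$ is a point of $\Map(BG, BGL_1A)$. The component containing it is $BGL_1$ of the Hochschild cohomology spectrum $THH^\bullet(\Sph[G],A)$, where $A$ is a bimodule through $\varphi$. If $\varphi$ comes from a homomorphism to a connected group $H$, this spectrum is the $p$-completed limit of the string topology prospectrum $H^{hG}$ of \cite[\S 4]{gw}. We show that it is connective for every augmented $\varphi$; compare \cite{feshsegal}. So string topology describes each component of the space of augmented maps, and Theorem \ref{main_thm} lists the components.

The invertible maps can be described completely. Let $\Pic(BG) = \Z \times [BG,BGL_1\Sph]$ be the group of $p$-complete stable spherical fibrations on $BG$, and let $\Out(BG\pc)$ be the group of homotopy classes of self-equivalences of $BG\pc$.

\begin{theorem} \label{morita_thm}
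Let $G$ and $H$ be connected compact Lie groups. Then $\Sph[G]$ and $\Sph[H]$ are Morita equivalent if and only if $BG\pc \simeq BH\pc$. The derived Picard group of $\Sph[G]$ is
$$\pi_0 {\rm Aut}\big(\Perf(\Sph[G])\big) \cong \Pic(BG) \rtimes \Out(BG\pc).$$
\end{theorem}

Assembling the primes gives an integral statement.

\begin{theorem} \label{torelli_thm}
For connected compact Lie groups $G$ and $H$, the following are equivalent:
\begin{enumerate}
\item $G$ and $H$ are isomorphic. \label{iso_item}
\item $\Sigma^\infty G_+$ and $\Sigma^\infty H_+$ are Morita equivalent. \label{morita_item}
\item $LBG^{-TBG}$ and $LBH^{-TBH}$ are isomorphic pro-ring spectra. \label{pro_item}
\end{enumerate}
\end{theorem}

We use the following terminology. Ring spectra and their maps are $E_1$, in the sense of \cite{ha}. The exception is the term ``pro-ring spectrum,'' which refers, as in \cite{gw}, to an inverse system of ring objects in the homotopy category. A map of group rings is \emph{augmented} if it commutes with the augmentations up to a homotopy of ring maps. A Morita equivalence is an equivalence of $\infty$-categories of perfect modules. Until section \ref{string_section}, spectra, smash products and colimits are $p$-completed, and cohomology has coefficients in $\F_p$ unless we say otherwise. A spectrum has \emph{finite type} if it is bounded below and its homotopy groups are finitely generated over $\Z_p$.

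The proof of Theorem \ref{main_thm} has two parts. First let $G=P$ be a finite $p$-group. Koszul duality converts a ring map into a stable map as in (\ref{coring_item}). The Segal conjecture makes this a map of genuine $P$-spectra, and its geometric fixed points single out a homomorphism $P \to H$. The obstructions to identifying the ring map with this homomorphism lie in the cohomology of a cobar complex, which we show to vanish in the relevant degrees. The idea of recovering unstable information from a co-ring spectrum by the Segal conjecture appears, in the $E_\infty$ setting, in Yuan's work \cite{yuan}. Second, we prove a stable elements theorem for maps from $BG$ into the classifying space of the units of a local ring spectrum. This space need not be an infinite loop space, but the indeterminacy at each stage of its obstruction theory is nevertheless preserved by transfers. In the notation of the next section, the two parts fit into the diagram
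$$\xymatrix{
 & [BG,Y]_{\nc} \ar[r] \ar[d] & [BG,Y]_{\co} \ar[d] \\
\Rep_p(G,H) \ar[r] & \varprojlim_P [BP,Y]_{\nc} \ar[r] & \varprojlim_P [BP,Y]_{\co}
}$$
where $Y = BH\pc$. Sections \ref{coring_section} and \ref{pgroup_section} treat the bottom row, and section \ref{lie_section} treats the vertical maps. The last two sections contain the applications.

\section{The ring spectra and their modules}

\subsection{Quotient stacks}

Fix a compact Lie group $H$ and a finite $H$-CW complex $X$ whose Borel construction $X_{hH}$ is connected with finite fundamental group. Write $\X = [X/H]$ for the quotient stack, and set
$$Y := (X_{hH})\pc, \qquad A := \Sph[\Omega Y].$$
The map $X_{hH} \to Y$ is a mod $p$ equivalence, and $\pi_1 Y$ is a finite $p$-group \cite[Proposition III.1.11]{ako}. The mod $p$ homology of $Y$ is finite in each degree. Hence so is that of its universal cover, and that of $\Omega Y$. It follows that $A$ is connective of finite type, and that $\pi_0 A = \Z_p[\pi_1 Y]$ is a local ring with residue field $\F_p$.

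\begin{definition}
For a finite $p$-group $P$, let $\Rep(P,\X)$ be the set of $H$-conjugacy classes of pairs $r = (\rho,c)$, where $\rho \colon P \to H$ is a homomorphism and $c \in \pi_0(X^{\rho(P)})$. Let $\Rep_p(G,\X)$ be the limit of these sets over the finite $p$-subgroups of $G$.
\end{definition}

The set $\Rep(P,\X)$ is finite. A point of $c$ gives a $\rho$-equivariant map $* \to X$, and so a map $f_r \colon BP \to Y$, well defined up to homotopy.

\begin{example} \label{examples}
If $X$ is a point, then $\Rep_p(G,\X) = \Rep_p(G,H)$. If also $\pi_0 H$ is a $p$-group, then $H \to \Omega Y$ is a mod $p$ equivalence and $A = \Sph[H]$. If instead $H$ is trivial and $X$ is simply connected, then $\Rep_p(G,\X)$ has one element and $A = \Sph[\Omega X]$.
\end{example}

\subsection{Local systems}

A local system on a space $B$ is a functor from $B$ to spectra; on $BG$ this is a naive $G$-spectrum. We write $\Gamma(B;E)$ for its spectrum of sections, and $E^i(B) = \pi_{-i}\Gamma(B;E)$.

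\begin{definition}
Let $B$ be a connected space. Define $[B,Y]_{\nc}$ to be the set of equivalence classes of local systems $M$ on $B$ of free $A$-modules of rank one, such that $M \wedge_A \Sph$ is equivalent to the constant system $\Sph$. Define $[B,Y]_{\co}$ to be the set of \emph{grouplike} elements of $\pi_0\Gamma(B;\Sph[Y])$, that is, those $x$ with
$$\epsilon x = 1 \qquad {\rm and} \qquad \Delta x = x \wedge x.$$
Here $\epsilon$ and $\Delta$ are induced by $Y \to *$ and $Y \to Y \times Y$.
\end{definition}

Ring maps $\Sph[G] \to A$ are the same as based maps $BG \to BGL_1A$, and forgetting the basepoint has the effect of dividing by conjugation. So when $X$ is a point, $[BG,Y]_{\nc}$ and $[BG,Y]_{\co}$ are the sets (\ref{ring_item}) and (\ref{coring_item}) of Theorem \ref{main_thm}. If $Y$ is simply connected, every unit of $\pi_0A = \Z_p$ extends to an automorphism of every local system, and therefore conjugate ring maps are homotopic.

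We identify $A$-modules with local systems on $Y$, so that $M$ becomes a local system on $B \times Y$. For a space $Z$ over $Y$, let $M(Z)$ be the colimit of $M$ over $Z$. This is a local system on $B$, and the definition still makes sense if $Z$ varies in a family over $B$. There are natural equivalences
$$M(Y) \simeq M \wedge_A \Sph, \qquad M(Z \times K) \simeq M(Z) \wedge \Sph[K],$$
where products are mapped to $Y$ through the first factor. If $M \in [B,Y]_{\nc}$, the diagonal of $Y$ gives a map
$$x_M \colon \Sph \simeq M(Y) \longrightarrow M(Y \times Y) \simeq \Sph[Y].$$
It does not depend on the trivialization of $M(Y)$, which is used on both sides. It is grouplike because the diagonal is coassociative and counital.

A map $f \colon B \to Y$ defines $M_f \in [B,Y]_{\nc}$, whose value at $(b,y)$ is $\Sph[-]$ of the space of paths from $f(b)$ to $y$. We have $x_{M_f} = \Sigma^\infty f$. By the Yoneda lemma, maps $M_f \to M$ are the same as sections of the local system $f^*M$ given by $b \mapsto M(b,f(b))$.

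\begin{theorem} \label{general_thm}
Let $G$ be a compact Lie group. For each $(r_P) \in \Rep_p(G,\X)$ there is a unique $M \in [BG,Y]_{\nc}$ which restricts to $M_{f_{r_P}}$ on every finite $p$-subgroup $P$. The resulting functions
$$\Rep_p(G,\X) \longrightarrow [BG,Y]_{\nc} \xrightarrow{\ M \mapsto x_M \ } [BG,Y]_{\co}$$
are bijections. Moreover, $\Gamma(BG;\End_A(M))$ is connective for every $M \in [BG,Y]_{\nc}$.
\end{theorem}

The last spectrum is $THH^\bullet(\Sph[G],A)$. By Example \ref{examples}, Theorem \ref{main_thm} and Corollary \ref{sullivan_cor} are special cases.

\subsection{A cosimplicial model for $f^*M$}

For $y \in Y$, let $Z^\bullet_y$ be the cosimplicial space over $Y$ with $Z^n_y = Y \times Y^n$. Number the coordinates from $0$ to $n$. The coface $d^i$ repeats coordinate $i$ for $0 \le i \le n$, the coface $d^{n+1}$ appends $y$, and the codegeneracies omit one of the coordinates $1,\dots,n$. It is coaugmented by the point $y \to Y$.

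Given $M \in [B,Y]_{\nc}$ and $f \colon B \to Y$, we take $y=f(b)$ and obtain a cosimplicial local system $C^\bullet = M(Z^\bullet_f)$ on $B$. Its terms are $C^n \simeq \Sph[Y]^{\wedge n}$. In the homotopy category of local systems it is a cobar construction:
\begin{equation} \label{cobar_eq}
d^0 = x_M \wedge 1, \qquad d^i = \Delta \ \mbox{on factor $i$} \quad (1 \le i \le n), \qquad d^{n+1} = 1 \wedge \Sigma^\infty f,
\end{equation}
and the codegeneracies apply $\epsilon$ to one factor. The following is a form of Dwyer's convergence theorem \cite{dwyer}.

\begin{proposition} \label{tot_prop}
The coaugmentation $f^*M \to \Tot(C^\bullet)$ is an equivalence.
\end{proposition}

\begin{proof}
For a local system $E$ on $Y$, let $R(E)$ be the cofibre of $E_y \to \Tot \, E(Z_y^\bullet)$. This is an exact functor. We may check the proposition at one point of $B$, and modulo $p$. So it suffices to show that $R(E)=0$ when $E$ is bounded below and its homotopy groups are killed by $p^2$.

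The fibre of $\Tot_n \to \Tot_{n-1}$ is $E(Y) \wedge (\Sigma^{-1}\Sigma^\infty Y)^{\wedge n}$. Since $Y$ is connected, $R$ lowers connectivity by at most one. If $E$ is constant, then $R(E)=0$, because $Z^\bullet_y$ has an extra codegeneracy once its map to $Y$ is forgotten. As $\pi_1Y$ is a finite $p$-group, each Postnikov layer of $E$ is a finite extension of constant systems. Therefore $R(E) \simeq R(\tau_{\ge c}E)$ for all $c$, and so $R(E)=0$.
\end{proof}

\section{The co-ring spectra} \label{coring_section}

In this section $P$ is a finite $p$-group. We determine the grouplike maps from $BP$ to $\Sph[Y]$, and prove a vanishing theorem for their cobar complexes.

\subsection{A genuine equivariant model for $\Sph[Y]$}

For a compact Lie group $K$, let $E(P,K)$ be the universal $(P \times K)$-space on which $K$ acts freely, and let $B(P,K) = E(P,K)/K$. Define a $P$-space
$$\Y := E(P,H) \times_H X.$$
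There is a $P$-map $X_{hH} \to \Y$, with trivial action on the source, which is a nonequivariant equivalence. For $Q \le P$, the fixed set $\Y^Q$ is the disjoint union of the spaces $(X^{\rho(Q)})_{hC_H(\rho)}$ over $\rho \in \Rep(Q,H)$; see \cite{lm}. Thus $\pi_0(\Y^Q) = \Rep(Q,\X)$.

Write $\Sph_P[-]$ for the $p$-completed genuine suspension spectrum. We use the extension of Carlsson's theorem \cite{carlsson} due to May, Snaith and Zelewski \cite{msz}: for every compact Lie group $K$, the map from the fixed points of $\Sph_P[B(P,K)]$ to its homotopy fixed points is an equivalence.

\begin{lemma} \label{segal_lem}
For all $n \ge 0$, the natural map $\pi_*^P\,\Sph_P[\Y^n] \to \pi_*\Gamma(BP;\Sph[Y^n])$ is an isomorphism.
\end{lemma}

\begin{proof}
We have $\Y^n = E(P,H^n) \times_{H^n} X^n$. The equivariant cells of $X^n$ build this space from finitely many pieces $B(P,K) \times D^m$ with $K \le H^n$. Apply the theorem just quoted to each piece.
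\end{proof}

These isomorphisms respect products, diagonals and counits. So each $x \in [BP,Y]_{\co}$ is a grouplike map $\Sph \to \Sph_P[\Y]$ in the genuine homotopy category. If $y \in \Y^P$ lies in the component $r$, then $\Sigma^\infty f_r$ corresponds to the inclusion of $y$.

\subsection{Geometric fixed points}

Let $Q \le P$ have Weyl group $W = N_P(Q)/Q$. We regard $\Phi^Q$ as a symmetric monoidal functor to naive $W$-spectra. It takes $x$ to a grouplike map $x_Q \colon \Sph \to \Sph[\Y^Q]$.

\begin{lemma} \label{component_lem}
Let $x \in [BP,Y]_{\co}$. There is a point $y \in \Y^P$ with the following property: for each $Q \le P$, the map $x_Q$ factors $W$-equivariantly through $\Sph[K_Q]$, where $K_Q$ is the component of $\Y^Q$ containing $y$.
\end{lemma}

\begin{proof}
The underlying class of $x_Q$ is a grouplike element of $\Z_p[\pi_0\Y^Q]$. Its coefficients are orthogonal idempotents with sum $1$, so it is the class of a single component $K_Q$. Choose $y \in K_P$.

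To show that $y \in K_Q$ for all $Q$, it suffices to show that $K_{Q'} \subseteq K_Q$ when $Q$ has index $p$ in $Q'$. By the tom Dieck splitting, $x$ is a $\Z_p$-linear combination of classes represented by $P$-maps $P/R \to \Y$. The image of such a class under $\Phi^Q$ is the sum of the images of the points of $(P/R)^Q$. This set is the union of $(P/R)^{Q'}$ and some free orbits of $Q'/Q$. Let $K$ be the component of $\Y^Q$ containing $K_{Q'}$. It is invariant under $Q'/Q$, so each free orbit contributes $0$ or $p$ to its coefficient. Hence the coefficient of $K$ in $x_Q$ is congruent mod $p$ to the sum of the coefficients in $x_{Q'}$ of the components of $\Y^{Q'}$ lying in $K$. This sum is $1$, so $K=K_Q$.

Now split $\Sph[\Y^Q] = D \vee D'$, where $D = \Sph[K_Q]$ and $D'$ comes from the other components. Let $e \colon D \vee D' \to \Sph$ be zero on $D$ and the counit on $D'$. Since $x_Q$ is grouplike, $e x_Q$ is an idempotent in $\pi_0\Gamma(BW;\Sph)$. It has degree zero, so the idempotent $1-ex_Q$ is invertible, and $ex_Q=0$. The component of $x_Q$ in $D'$ is then
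$$(e \wedge 1)\Delta x_Q = (e x_Q) \wedge x_Q = 0. \qedhere$$
\end{proof}

\subsection{The cobar complex}

With $x$ and $y$ as in Lemma \ref{component_lem}, let $\Omega^\bullet$ be the cosimplicial object of the genuine homotopy category with $\Omega^n = \Sph_P[\Y^n]$, whose structure maps are given by (\ref{cobar_eq}) with $x$ and $y$ in place of $x_M$ and $\Sigma^\infty f$. We view cosimplicial abelian groups as cochain complexes, with $d = \sum (-1)^i d^i$.

\begin{lemma} \label{local_lem}
For each $Q \le P$, the complex $\pi_t\big((\Phi^Q\Omega^\bullet)_{hW}\big)$ has no cohomology in degrees $s>t$. If $t=0$, its differential vanishes in degree zero.
\end{lemma}

\begin{proof}
The spectrum $\Phi^Q\Omega^n = (D \vee D')^{\wedge n}$ splits into summands indexed by words in $D$ and $D'$. Both are sub-co-ring spectra, and $x_Q$ and $y$ lie in $D$. So the complex is the direct sum of the part $D^{\wedge \bullet}$ and the part in which $D'$ occurs.

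The second part is contractible. Consider a word whose first letter $D'$ is in position $k$. If the next letter is also $D'$, let $h$ be $(-1)^k$ times the counit on factor $k$; otherwise let $h=0$. On this summand
$$hd^i = -d^ih \quad (i<k), \qquad hd^k = (-1)^k\,\id, \qquad hd^i = d^{i-1}h \quad (i>k),$$
and hence $hd+dh = \id$.

For the first part, use $y$ to write $D = \Sph \vee \overline{D}$, where $\overline{D}$ is the fibre of the counit. The normalized complex is $\pi_t\big((\overline{D}{}^{\wedge s})_{hW}\big)$ in degree $s$. Since $K_Q$ is connected, $\pi_i\overline{D}=0$ for $i \le 0$. So this group is zero for $s>t$, which proves both assertions.
\end{proof}

\begin{proposition} \label{vanishing_prop}
The function $r \mapsto \Sigma^\infty f_r$ is a bijection $\Rep(P,\X) \to [BP,Y]_{\co}$. Moreover, $H^s(\pi_t^P\Omega^\bullet)=0$ for $s>t$.
\end{proposition}

\begin{proof}
Choose families of subgroups $\emptyset = \mathcal{F}_0 \subset \dots \subset \mathcal{F}_m$, ending with the family of all subgroups, such that $\mathcal{F}_i \setminus \mathcal{F}_{i-1}$ is the conjugacy class of one subgroup $Q_i$. Let $W_i$ be its Weyl group. For a genuine $P$-spectrum $E$ there are natural cofibre sequences
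$$(E\mathcal{F}_{i-1\,+} \wedge E)^P \longrightarrow (E\mathcal{F}_{i\,+} \wedge E)^P \longrightarrow (\Phi^{Q_i}E)_{hW_i}.$$
They split when $E$ is a suspension spectrum \cite[V.11]{lms}. The complexes $L_i^\bullet = \pi_t^P(E\mathcal{F}_{i\,+} \wedge \Omega^\bullet)$ therefore form a finite filtration of $\pi_t^P\Omega^\bullet$, whose quotients are the complexes of Lemma \ref{local_lem}. This proves the vanishing statement.

Now take $t=0$. We claim that every element of $L_i^0$ is a cocycle. Every element of $L_i^0/L_{i-1}^0$ is a cocycle by Lemma \ref{local_lem}, and it lifts to a cocycle in $L_i^0$ because $H^1(L_{i-1}^\bullet)=0$. The claim follows by induction. In particular,
$$0 = d(1) = x-y.$$
So $x = \Sigma^\infty f_r$, where $r$ is the component of $y$. Finally, $r$ is recovered from $\Sigma^\infty f_r$ by applying $\Phi^P$.
\end{proof}

\section{The proof of Theorem \ref{general_thm} for finite $p$-groups} \label{pgroup_section}

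We need a standard observation on the spectral sequence of \cite[Chapter X]{bk}.

\begin{lemma} \label{bk_lem}
Let $V^\bullet$ be a cosimplicial spectrum with $H^s(\pi_tV^\bullet)=0$ for $s>t$. Then $\Tot \, V^\bullet$ is connective, and $\pi_0\Tot \, V^\bullet \to H^0(\pi_0V^\bullet)$ is surjective.
\end{lemma}

\begin{proof}
Let $I_{i,n}$ be the image of $\pi_i\Tot_{n+1} \to \pi_i\Tot_n$. The tower $\{I_{i,n}\}_n$ has the same $\varprojlim$ and $\varprojlim^1$ as the tower $\{\pi_i\Tot_n\}_n$. In the derived exact couple, the kernel of $I_{i,n} \to I_{i,n-1}$ is a quotient of $H^n(\pi_{n+i}V^\bullet)$, and its cokernel embeds in $H^{n+1}(\pi_{n+i}V^\bullet)$. So $I_{i,n}=0$ for $i<0$, and the maps in the tower $\{I_{0,n}\}$ are surjective. Since $I_{0,0} = H^0(\pi_0V^\bullet)$, the result follows from the Milnor sequence.
\end{proof}

\begin{proposition} \label{pgroup_prop}
Theorem \ref{general_thm} holds when $G=P$ is a finite $p$-group.
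\end{proposition}

\begin{proof}
Here $\Rep_p(P,\X) = \Rep(P,\X)$, and the composite of the two functions is a bijection by Proposition \ref{vanishing_prop}. So let $M \in [BP,Y]_{\nc}$, and choose $f=f_r$ with $x_M = \Sigma^\infty f$. We must show that $M \simeq M_f$.

Put $V^\bullet = \Gamma(BP;C^\bullet)$. By Proposition \ref{tot_prop}, its totalization is $\Gamma(BP;f^*M)$. By (\ref{cobar_eq}) and Lemma \ref{segal_lem}, the cosimplicial group $\pi_tV^\bullet$ is isomorphic to $\pi_t^P\Omega^\bullet$. So Lemma \ref{bk_lem} applies, and the cocycle $1 \in \pi_0V^0$ lifts to a section of $f^*M$. This section is a map $M_f \to M$ which becomes an equivalence after applying $- \wedge_A \Sph$. At a point of $BP$ it is given by an element of $\pi_0A$ whose augmentation is a unit. As $\pi_0A$ is local, that element is a unit, and $M_f \to M$ is an equivalence.

It follows that $\End_A(M) \simeq f^*M$. Its spectrum of sections is connective by Lemma \ref{bk_lem}.
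\end{proof}

\section{Passage to compact Lie groups} \label{lie_section}

Let $G$ be a compact Lie group with maximal torus $T$. Let $N \le N_G(T)$ be the preimage of a Sylow $p$-subgroup of $N_G(T)/T$. The Euler characteristic $\chi = \chi(G/N)$ is prime to $p$. The group $N$ has a dense subgroup $N_\infty$, which we regard as discrete, that is an extension of $N/T$ by the $p$-power torsion subgroup $T_\infty$ of $T$. It is an increasing union of finite $p$-groups $N_k$. Every discrete $p$-toral subgroup of $G$, and in particular every finite $p$-subgroup, is conjugate to a subgroup of $N_\infty$. The same holds with $N$ in place of $G$. For these facts see \cite[\S 9]{blo}.

\subsection{Limit and transfer arguments}

For closed subgroups $K \le K'$, the Becker--Gottlieb transfer is induced by a map $\Sph \to \Sph[K'/K]$ of local systems on $BK'$, whose composite with the counit has degree $\chi(K'/K)$. It therefore defines a map $\tr \colon E^*(BK) \to E^*(BK')$ for any local system $E$ on $BK'$, naturally in $E$.

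\begin{lemma} \label{detect_lem}
Let $E$ be a local system of finite type spectra on $BG$. Then $E^*(BN) \cong \varprojlim_k E^*(BN_k)$, and $E^*(BG)$ embeds in this group.
\end{lemma}

\begin{proof}
The fibre of $BN_\infty \to BN$ is $K(\Z[1/p]^{\dim T},1)$, which is $\F_p$-acyclic. So $E^*(BN) = E^*(BN_\infty)$. Each group $E^i(BN_k)$ is the inverse limit of the finitely generated $\Z_p$-modules $(\tau_{\le n}E)^i(BN_k)$. These groups are therefore compact, the restriction maps are continuous, and their $\varprojlim^1$ vanishes. This gives the isomorphism. The composite $\Sph \to \Sph[G/N] \to \Sph$ is an equivalence, so restriction from $BG$ to $BN$ is injective.
\end{proof}

\begin{lemma} \label{stable_lem}
Let $E$ be as above, and let $\delta \colon E \to \Sigma^m H\F_p$ be a map to a constant local system. For a space $B$ over $BG$, put
$$F(B) = H^m(B)/\delta(E^0(B)).$$
Then $F(BG) \to \varprojlim_P F(BP)$ is an isomorphism, where $P$ runs over the finite $p$-subgroups of $G$.
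\end{lemma}

\begin{proof}
Transfers commute with $\delta$, so they descend to $F$. In particular $F(BG) \to F(BN)$ is injective. Inverse limits of compact groups are exact, so Lemma \ref{detect_lem} gives $F(BN) \cong \varprojlim_k F(BN_k)$. This proves injectivity.

Let $(c_P)$ be a compatible family, and let $c \in F(BN)$ be the class restricting to each $c_{N_k}$. Then $c$ restricts to $c_R$ on every finite $p$-subgroup $R$ of $N$, since $R$ is conjugate in $N$ to a subgroup of some $N_k$. For a finite $p$-subgroup $P$ of $G$, the double coset formula \cite{feshtransfer} has the form
$$\tr_N^G(c)|_P = \sum_i n_i \, \tr_{R_i}^P(g_i^*c).$$
Here $R_i = P \cap g_iNg_i^{-1}$, and the $n_i$ are integers with $\sum_i n_i[P:R_i] = \chi$. The formula holds in ordinary cohomology, and hence in its quotient $F$. By compatibility $g_i^*c = c_P|_{R_i}$, so the right side is $\chi \cdot c_P$. Thus $\chi^{-1}\tr_N^G(c)$ restricts to the given family.
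\end{proof}

\subsection{Units of local ring spectra}

Call a ring spectrum $R$ \emph{admissible} if it is connective of finite type and $\pi_0R$ is local with residue field $\F_p$. Let $U(R) \subseteq GL_1R$ be the union of the components with residue $1$. A map $B \to BU(R)$ classifies a local system $M$ of free $R$-modules of rank one, together with a trivialization of $M \wedge_R H\F_p$. If $B$ is connected, the homotopy class of the map does not depend on the trivialization, since $M$ can be rescaled by integers prime to $p$. Further,
\begin{equation} \label{pi1_eq}
\pi_1\big(\Map(B,BU(R)),M\big) = \{ u \in \pi_0\Gamma(B;\End_R(M)) : u \mbox{ has residue } 1 \}.
\end{equation}

\begin{theorem} \label{units_thm}
For every admissible ring spectrum $R$, restriction to finite $p$-subgroups is a bijection
$$[BG,BU(R)] \longrightarrow \varprojlim_P \, [BP,BU(R)].$$
\end{theorem}

\begin{proof}
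The statement holds for $R = H\F_p$, when $BU(R)$ is contractible. We show that it is preserved by two constructions.

\emph{Small extensions.} Let $R' \to R$ be a map of admissible ring spectra which is surjective on homotopy groups and has fibre $\Sigma^jH\F_p$. Assume the theorem for $R$. The map $BU(R') \to BU(R)$ has fibre $K(\F_p,j+1)$. Both actions of $\pi_0R'$ on $\F_p$ are through the residue field, so conjugation acts trivially on it. The fibration is therefore principal, classified by some $\kappa \in H^{j+2}(BU(R))$.

Let $(M'_P)$ be a compatible family for $R'$. Its reduction comes from a unique $M \in [BG,BU(R)]$. The pullback of $\kappa$ to $BG$ vanishes on every $BP$, so it is zero by Lemma \ref{detect_lem}. Choose a lift $M'$ of $M$. There is a cofibre sequence of local systems on $BG$
$$\End_{R'}(M') \longrightarrow \End_R(M) \stackrel{\delta}{\longrightarrow} \Sigma^{j+1}H\F_p.$$
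Let $F$ be the functor of Lemma \ref{stable_lem} associated to $\delta$.

Let $B$ be a connected space over $BG$. The group $H^{j+1}(B)$ acts naturally and transitively on the set of elements of $[B,BU(R')]$ lying over $M|_B$. The stabilizer of $M'|_B$ consists of the obstructions to lifting the elements $u$ of (\ref{pi1_eq}) to automorphisms of $M'|_B$. Any lift of an automorphism to an endomorphism is invertible. So the obstruction for $u$ is the obstruction to a section of the fibration over $B$ obtained by pulling back
$$\Omega^\infty\End_{R'}(M') \longrightarrow \Omega^\infty\End_R(M)$$
along $u$. Up to sign this is $\delta(u)$; the additive and multiplicative identifications of the coefficient group with $\F_p$ agree because $u$ has residue $1$. Now $\delta(1)=0$, and every element of $\pi_0\Gamma(B;\End_R(M))$ differs by an integer from one of residue $1$. So the stabilizer is the whole image of $\delta$.

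The lifts of $M|_B$ are thus naturally parametrized by $F(B)$. The family $(M'_P)$ is an element of $\varprojlim_P F(BP)$, and by Lemma \ref{stable_lem} it comes from exactly one lift of $M$. This proves the theorem for $R'$.

\emph{Limits.} Let $R$ be the limit of a tower of admissible ring spectra $R_n$, with maps surjective on homotopy groups, where each $R_n$ has finitely many nonzero homotopy groups. For $B=BG$ or $BP$, the groups (\ref{pi1_eq}) for $R_n$ are closed subgroups of the units of finite $\Z_p$-algebras. They are compact, so their $\varprojlim^1$ is trivial, and
$$[B,BU(R)] = \varprojlim_n \, [B,BU(R_n)].$$
Hence the theorem for all $R_n$ implies it for $R$.

These two constructions produce every admissible $R$. Indeed, filter $\pi_jR$ by sub-bimodules $J_n$ with successive quotients $\F_p$, so that $\pi_jR = \varprojlim \pi_jR/J_n$. For $j=0$ this presents $\pi_0R$ as a limit of iterated small extensions of $\F_p$. For $j>0$, the ring $\tau_{\le j}R$ is a square-zero extension of $\tau_{\le j-1}R$ by $\Sigma^j\pi_jR$ \cite[Corollary 7.4.1.28]{ha}. Pushing the extension forward along $\pi_jR \to \pi_jR/J_n$ presents it as a limit of iterated small extensions of $\tau_{\le j-1}R$. Finally, $R$ is the limit of the $\tau_{\le j}R$.
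\end{proof}

\subsection{A proof of Theorem \ref{general_thm}}

The set $[B,Y]_{\nc}$ is the preimage of the trivial class under
$$[B,BU(A)] \longrightarrow [B,BU(\Sph)].$$
Applying Theorem \ref{units_thm} to $A$ and to $\Sph$, and then Proposition \ref{pgroup_prop}, we obtain
$$[BG,Y]_{\nc} \cong \varprojlim_P \, [BP,Y]_{\nc} \cong \Rep_p(G,\X) \cong \varprojlim_P \, [BP,Y]_{\co}.$$
This composite factors through $[BG,Y]_{\co}$, which embeds in the last set by Lemma \ref{detect_lem}. So $M \mapsto x_M$ is a bijection. For $E = \End_A(M)$ and $i>0$, the groups $E^i(BN_k)$ vanish by Proposition \ref{pgroup_prop}. Hence $E^i(BG)=0$ by Lemma \ref{detect_lem}. \qed

\section{Morita equivalences} \label{morita_section}

From now on all of the compact Lie groups $G$, $H$ are connected. Families may be composed by the rule $(\sigma\rho)_P = \sigma_{\rho_P(P)} \circ \rho_P$. The bijections of Theorem \ref{main_thm} respect composition, because ring maps and grouplike maps are determined by their restrictions to finite $p$-subgroups.

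\subsection{Realizing invertible families}

Let $\mathcal{F}_G$ be the fusion system of $G$, that is, the category of subgroups of $N_\infty = N_\infty^G$ and homomorphisms given by conjugation in $G$. Broto, Levi and Oliver \cite[Theorem 9.10]{blo} show that $BG\pc$ is the $p$-completed nerve of a centric linking system for $\mathcal{F}_G$. Levi and Libman \cite{ll} show that such linking systems are unique. Consequently any isomorphism $N_\infty^G \to N_\infty^H$ which carries $\mathcal{F}_G$ onto $\mathcal{F}_H$ extends to a homotopy equivalence $BG\pc \to BH\pc$.

\begin{proposition} \label{realize_prop}
Let $x \colon \Sph[BG] \to \Sph[BH]$ and $x' \colon \Sph[BH] \to \Sph[BG]$ be grouplike maps which induce mutually inverse isomorphisms on $H^*(-;\Z_p) \otimes \Q$. Then $x = \Sigma^\infty f$ for a homotopy equivalence $f \colon BG\pc \to BH\pc$.
\end{proposition}

\begin{proof}
Let $\rho \in \Rep_p(G,H)$ correspond to $x$. Choose representatives of the $\rho_{N_k}$ successively, so that each extends the previous one. After a conjugation, they define a homomorphism $\phi \colon N_\infty^G \to N_\infty^H$. Suppose that $g \in G$ conjugates a subgroup $R \le N_\infty^G$ into $N^G_\infty$. For each $k$, the set of $h \in H$ such that
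$$\phi(gag^{-1}) = h\phi(a)h^{-1} \quad \mbox{for all } a \in R \cap N_k$$
is closed and nonempty. By compactness one $h$ works for all $k$, so $\phi$ preserves fusion. In the same way $x'$ gives a fusion-preserving homomorphism $\psi \colon N_\infty^H \to N_\infty^G$.

Consider $\theta = \psi\phi$. It preserves the maximal divisible subgroup $T_\infty$, and so induces an endomorphism $\alpha$ of $V = \pi_1(T) \otimes \Q_p$. The ring $H^*(BG;\Z_p) \otimes \Q$ consists of the polynomials on $V$ invariant under the Weyl group $W_G$, and by hypothesis $\alpha$ fixes each of them. Invariants separate orbits, so $V$ is the union of the finitely many subspaces $\ker(\alpha - w)$ for $w \in W_G$. Hence $\alpha \in W_G$.

The kernel of $\theta$ is then a normal subgroup meeting $T_\infty$ trivially. It centralizes $T_\infty$, and hence $T$. As $G$ is connected, it lies in $T \cap N_\infty = T_\infty$, and so is trivial. Thus $\theta$ is injective, and bijective on the finite index subgroup $T_\infty$, so it is an automorphism. Some power of $\theta$ is the identity on both $T_\infty$ and $N_\infty/T_\infty$. Such automorphisms form the torsion group of cocycles $Z^1(N_\infty/T_\infty;T_\infty)$. So $\theta$ has finite order.

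The same argument applies to $\phi\psi$, so $\phi$ and $\psi$ are isomorphisms. Since $\theta$ has finite order, the inclusions
$$\theta(\mathcal{F}_G) \subseteq \psi(\mathcal{F}_H) \subseteq \mathcal{F}_G$$
are equalities. Thus $\phi(\mathcal{F}_G) = \mathcal{F}_H$, and $\phi$ extends to a homotopy equivalence $f$. The maps $\Sigma^\infty f$ and $x$ agree on every $BN_k$, so they are equal by Lemma \ref{detect_lem}.
\end{proof}

\subsection{A proof of Theorem \ref{morita_thm}}

\begin{lemma} \label{rank_lem}
Let $M$ be a perfect module over $A = \Sph[H]$ whose endomorphism ring is connective with $\pi_0 = \Z_p$. Then $M \simeq \Sigma^aA$ for some integer $a$.
\end{lemma}

\begin{proof}
Since $A$ is connective and local, $M$ has a finite cell structure with one cell for each basis element of $\pi_*(M \wedge_A H\F_p)$. Let $a$ and $b$ be the least and greatest dimensions of cells. Collapsing onto a top cell and including a bottom cell gives a map
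$$M \longrightarrow \Sigma^bA \longrightarrow \Sigma^{b-a}M$$
which is nonzero after applying $- \wedge_A H\F_p$. So $\pi_{a-b}\End_A(M) \ne 0$, which forces $a=b$. Then $M \simeq \Sigma^aA^n$, and $\pi_0\End_A(M)$ is the ring of $n \times n$ matrices over $\Z_p$. Hence $n=1$.
\end{proof}

An equivalence $\Perf(\Sph[G]) \to \Perf(\Sph[H])$ is determined by the image $M$ of the free module, together with its $G$-action. This is a local system on $BG$ whose fibre, by the lemma, is a shift of $\Sph[H]$. So $L = M \wedge_{\Sph[H]} \Sph$ is an element of $\Pic(BG)$. The group $\Pic(BG)$ acts on $\Perf(\Sph[G])$ by the fibrewise smash product, and there is a unique element whose action replaces $M$ by a system with trivial $L$. The resulting equivalence is extension of scalars along an augmented ring map $\varphi \colon \Sph[G] \to \Sph[H]$. As the functor is fully faithful, $\varphi$ is an equivalence. Thus every Morita equivalence factors uniquely as an element of $\Pic(BG)$ followed by an augmented ring equivalence.

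The grouplike maps associated to $\varphi$ and $\varphi^{-1}$ are mutually inverse. By Proposition \ref{realize_prop} and Theorem \ref{main_thm}, $\varphi$ is induced by a homotopy equivalence $f \colon BG\pc \to BH\pc$. Conversely, any such $f$ induces an augmented ring equivalence. This proves the first assertion.

When $G=H$, the homotopy class of $f$ is unique, because self-equivalences of $BG\pc$ are determined by their effect on $H^*(BG;\Z_p) \otimes \Q$ \cite{jmoself}. So the augmented automorphisms form the group $\Out(BG\pc)$. They preserve the fibrewise smash product of local systems on $BG\pc$, and therefore normalize $\Pic(BG)$. This gives the semidirect product. \qed

\section{Relationship to string topology} \label{string_section}

In this section spectra are not completed. We deduce Theorem \ref{torelli_thm} from the following integral form of Proposition \ref{realize_prop}.

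\begin{proposition} \label{integral_prop}
Let $x \colon \Sigma^\infty BG_+ \to \Sigma^\infty BH_+$ and $x' \colon \Sigma^\infty BH_+ \to \Sigma^\infty BG_+$ be maps which are grouplike after completion at each prime, and which induce mutually inverse isomorphisms in rational cohomology. Then $G \cong H$.
\end{proposition}

\begin{proof}
For each $p$, Proposition \ref{realize_prop} gives an equivalence $f_p \colon BG\pc \to BH\pc$ which induces $x^*$ on $H^*(-;\Z_p)$. Choose integral cohomology classes $c_i$ defining a rational equivalence $BH \to \prod_i K(\Z,2d_i)$. The arithmetic square of $BH$ is then a homotopy pullback
$$\xymatrix{
BH \ar[r] \ar[d] & \prod_p BH\pc \ar[d] \\
\prod_i K(\Q,2d_i) \ar[r] & \prod_i K(\widehat{\Z} \otimes \Q,2d_i).
}$$
The maps $f_p$ and the classes $x^*c_i$ define maps from $BG$ to two corners, which agree in the third. So there is a map $f \colon BG \to BH$ whose $p$-completion is $f_p$ for every $p$. Both spaces are simply connected with finitely generated homology groups, so $f$ is a homotopy equivalence. By a theorem of Notbohm \cite{notbohm}, compact Lie groups with homotopy equivalent classifying spaces are isomorphic.
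\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli_thm}]
Clearly (\ref{iso_item}) implies the other two statements.

Assume (\ref{morita_item}), and let $M$ be the image of the free module. By Lemma \ref{rank_lem}, the perfect complex $M \wedge_{\Sigma^\infty H_+} H\Z$ has one-dimensional homology modulo every prime. It is therefore a shift of $\Z$, and by the Hurewicz theorem $M$ is a shift of $\Sigma^\infty H_+$. Twisting by a spherical fibration, as in section \ref{morita_section}, we obtain an augmented equivalence $\Sigma^\infty G_+ \simeq \Sigma^\infty H_+$. The construction of $x_M$ did not require completion. Applied to this equivalence and its inverse, it gives maps $x$ and $x'$ which are grouplike and mutually inverse at each prime. So Proposition \ref{integral_prop} applies.

Assume (\ref{pro_item}). By \cite[Theorem 1.1]{gw}, the pro-ring spectrum $LBG^{-TBG}$ is isomorphic to
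$$G^{hG} = \{ F(EG_{n+},\Sigma^\infty G_+)^G \}_n,$$
where the spaces $BG_n = EG_n/G$ are homotopy finite and exhaust $BG$. The $G$-maps $\{1\} \to G \to \{1\}$ exhibit the pro-ring spectrum of Spanier--Whitehead duals $\{D(BG_{n+})\}$ as a retract of $G^{hG}$. An isomorphism $G^{hG} \cong H^{hH}$ therefore gives maps of pro-ring spectra in both directions between $\{D(BG_{n+})\}$ and $\{D(BH_{n+})\}$.

Dualizing one of them gives a compatible sequence of grouplike maps $\Sigma^\infty BG_{n+} \to \Sigma^\infty BH_+$. By the Milnor sequence these extend to a map $x$ on $\Sigma^\infty BG_+$. It is grouplike after $p$-completion, since $\varprojlim^1$ vanishes on towers of finitely generated $\Z_p$-modules. The other map gives $x'$ in the same way.

It remains to see that $x$ and $x'$ are inverse in rational cohomology. Let $J$ be the augmentation ideal of $H\Q \wedge G_+$, a local system on $BG$ with homotopy in positive degrees. If $d = \dim G$, the product $J^{\wedge (d+1)} \to H\Q \wedge G_+$ is null, because the target has no homotopy above degree $d$. So the kernel of the split surjection
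$$\varprojlim_n H_*\big(F(EG_{n+},\Sigma^\infty G_+)^G;\Q\big) \longrightarrow H^{-*}(BG;\Q)$$
is a nilpotent ideal. The quotient is a polynomial ring, so this kernel consists precisely of the nilpotent elements. It is therefore preserved by the given isomorphism. The induced isomorphism of quotient rings and its inverse are the maps induced by $x'$ and $x$. Proposition \ref{integral_prop} now gives $G \cong H$.
\end{proof}

\begin{thebibliography}{JMO95b}

\bibitem[AKO11]{ako} M.~Aschbacher, R.~Kessar, and B.~Oliver, \emph{Fusion systems in algebra and topology}, London Math. Soc. Lecture Note Ser. 391, Cambridge Univ. Press, 2011.

\bibitem[AM76]{am} J.~F. Adams and Z.~Mahmud, \emph{Maps between classifying spaces}, Invent. Math. \textbf{35} (1976), 1--41.

\bibitem[BK72]{bk} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

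\bibitem[BLO07]{blo} C.~Broto, R.~Levi, and B.~Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. \textbf{11} (2007), 315--427.

\bibitem[Car84]{carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. (2) \textbf{120} (1984), 189--224.

\bibitem[CNY24]{cny} S.~Carmeli, T.~Nikolaus, and A.~Yuan, \emph{Maps between spherical group rings}, arXiv:2405.06448.

\bibitem[Dwy74]{dwyer} W.~G. Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology \textbf{13} (1974), 255--265.

\bibitem[DZ87]{dz} W.~G. Dwyer and A.~Zabrodsky, \emph{Maps between classifying spaces}, Algebraic topology, Barcelona 1986, Lecture Notes in Math. 1298, Springer, 1987, 106--119.

\bibitem[Fes79]{feshtransfer} M.~Feshbach, \emph{The transfer and compact Lie groups}, Trans. Amer. Math. Soc. \textbf{251} (1979), 139--169.

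\bibitem[Fes87]{feshsegal} M.~Feshbach, \emph{The Segal conjecture for compact Lie groups}, Topology \textbf{26} (1987), 1--20.

\bibitem[GS08]{gs} K.~Gruher and P.~Salvatore, \emph{Generalized string topology operations}, Proc. London Math. Soc. (3) \textbf{96} (2008), 78--106.

\bibitem[GW08]{gw} K.~Gruher and C.~Westerland, \emph{String topology prospectra and Hochschild cohomology}, J. Topol. \textbf{1} (2008), 837--856.

\bibitem[JMO92]{jmo} S.~Jackowski, J.~McClure, and B.~Oliver, \emph{Homotopy classification of self-maps of $BG$ via $G$-actions, I and II}, Ann. of Math. (2) \textbf{135} (1992), 183--270.

\bibitem[JMO95a]{jmorev} S.~Jackowski, J.~McClure, and B.~Oliver, \emph{Maps between classifying spaces revisited}, Contemp. Math. \textbf{181} (1995), 263--298.

\bibitem[JMO95b]{jmoself} S.~Jackowski, J.~McClure, and B.~Oliver, \emph{Self homotopy equivalences of classifying spaces of compact connected Lie groups}, Fund. Math. \textbf{147} (1995), 99--126.

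\bibitem[Laz02]{lazarev} A.~Lazarev, \emph{Spaces of multiplicative maps between highly structured ring spectra}, arXiv:math/0209388.

\bibitem[LL15]{ll} R.~Levi and A.~Libman, \emph{Existence and uniqueness of classifying spaces for fusion systems over discrete $p$-toral groups}, J. London Math. Soc. (2) \textbf{91} (2015), 47--70.

\bibitem[LM86]{lm} R.~K. Lashof and J.~P. May, \emph{Generalized equivariant bundles}, Bull. Soc. Math. Belg. S\'er. A \textbf{38} (1986), 265--271.

\bibitem[LMS86]{lms} L.~G. Lewis, J.~P. May, and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Lur17]{ha} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mil84]{miller} H.~Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. (2) \textbf{120} (1984), 39--87.

\bibitem[MSZ89]{msz} J.~P. May, V.~P. Snaith, and P.~Zelewski, \emph{A further generalization of the Segal conjecture}, Quart. J. Math. Oxford (2) \textbf{40} (1989), 457--473.

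\bibitem[Not95]{notbohm} D.~Notbohm, \emph{On the ``classifying space'' functor for compact Lie groups}, J. London Math. Soc. (2) \textbf{52} (1995), 185--198.

\bibitem[Rag06]{ragnarsson} K.~Ragnarsson, \emph{Classifying spectra of saturated fusion systems}, Algebr. Geom. Topol. \textbf{6} (2006), 195--252.

\bibitem[Wei88]{weiss} A.~Weiss, \emph{Rigidity of $p$-adic $p$-torsion}, Ann. of Math. (2) \textbf{127} (1988), 317--332.

\bibitem[Yua23]{yuan} A.~Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. \textbf{36} (2023), 107--175.

\end{thebibliography}

\end{document}
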